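# The critical exponent for partial regularity of non-stationary shear thinning flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a monotone stress tensor with $p$-growth, $6/5<p\le2$. We study suitable weak solutions to
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla\pi=\operatorname{div}\big(S(t,x,\varepsilon(v))+F\big),\qquad\operatorname{div}v=0$$
in three dimensions, with $F$ Hölder continuous. We show that partial regularity holds in this class if and only if $p\ge9/5$. For every $6/5<p<9/5$ we construct a smooth tensor $S$ with convex potential, a force $F$, and a solution which is unbounded on every open set. The solution has arbitrarily small energy and satisfies the local energy equality. The failure is caused by convection: for the corresponding Stokes system, partial regularity holds for all $6/5<p\le2$.

## 1. Introduction

Solutions to nonlinear parabolic systems may have singularities, and in general one can only hope for regularity on an open set of full measure. Proofs of such partial regularity have two parts. The solution is compared with a solution to a linear system, for instance by the $\mathcal A$-caloric approximation [DM]. A Caccioppoli inequality then turns closeness of the functions into closeness of their gradients. For the Navier–Stokes equations the corresponding theory is that of Scheffer and Caffarelli–Kohn–Nirenberg [CKN]. It extends to four dimensions [DoGu, Wu].

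We are interested in fluids with shear dependent viscosity. Let $B\subset\mathbb R^3$ be the unit ball, $Q=(0,1)\times B$ and $z=(t,x)$. We consider
$$\partial_tv+\iota\operatorname{div}(v\otimes v)+\nabla\pi=\operatorname{div}\big(S(z,\varepsilon(v))+F\big),\qquad\operatorname{div}v=0\quad\text{in }Q.\tag{1.1}$$
Here $\varepsilon(v)$ is the symmetric gradient, with values in the space $\mathbb S^3$ of symmetric matrices. The choice $\iota=0$ gives the $p$-Stokes system and $\iota=1$ the $p$-Navier–Stokes system.

We call $S$ *admissible* if $S$ and $D_\xi S$ are continuous on $\overline Q\times\mathbb S^3$, $S(z,0)=0$,
$$D_\xi S(z,\xi)(\eta,\eta)\ge\lambda(1+|\xi|^2)^{\frac{p-2}2}|\eta|^2,\qquad|D_\xi S(z,\xi)|\le\Lambda(1+|\xi|^2)^{\frac{p-2}2}\tag{1.2}$$
with $\lambda,\Lambda>0$, and $S(\cdot,\xi)$ is $\alpha$-Hölder continuous for some $\alpha\in(0,1)$, uniformly for $\xi$ in bounded sets. The model is $S_0(\xi)=(1+|\xi|^2)^{\frac{p-2}2}\xi$. We always assume $F\in C^\alpha(\overline Q;\mathbb S^3)$.

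A distributional solution is *suitable* if $v\in L^\infty(0,1;L^2(B))\cap L^p(0,1;W^{1,p}(B))$, $\iota v\in L^3(Q)$, $\pi\in L^{3/2}(Q)$ and
$$\frac12\int_B\varphi|v|^2(t)+\int_0^t\!\!\int_B(S+F):\nabla(\varphi v)\le\int_0^t\!\!\int_B\frac{|v|^2}2\partial_t\varphi+\Big(\frac\iota2|v|^2+\pi\Big)v\cdot\nabla\varphi\tag{1.3}$$
for a.e. $t$ and all $0\le\varphi\in C_0^\infty(Q)$. If $\iota=0$, then $\pi$ is locally the sum of an $L^{p'}$-function and a spatially harmonic one. In that case (1.3) follows from the other conditions by mollification in space.

Weak solutions exist for $p>6/5$ [DRW, BDS]. Partial regularity is shown under restrictions on $p$ in [Se, GZ]. Breit [Br] developed the non-stationary $\mathcal A$-Stokes approximation as the comparison step of a general theory, and pointed out that a Caccioppoli inequality was missing. For the linear Stokes system such inequalities can be found in [Ji, Wo].

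The energy controls the cubic term in (1.3) only if $p\ge9/5$. One may ask whether this is merely a limitation of the method. The irregular solutions of [BMS] do not answer the question, since they belong to the energy class only for $p<6/5$.

The aim of this paper is to determine the range of $p$ in which partial regularity is true. For $6/5<p\le2$ we obtain the following.

* If $\iota=0$, or if $\iota=1$ and $p\ge9/5$, then every suitable weak solution has a Hölder continuous gradient on an open set of full measure (Theorem 2.4).
* If $\iota=1$ and $p<9/5$, there are a smooth admissible $S$, a force $F$ and a suitable weak solution which is **unbounded on every open subset of $Q$** (Theorem 4.2).

The second statement is our main result. The solution belongs to $L^3(Q)$ and satisfies (1.3) with equality. So the obstruction is neither a lack of integrability nor a defect in the energy balance.

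The first statement is proved in Section 2 by the compactness method of [Ev, Se, Li]. We include it because it shows that the counterexample is sharp within one and the same class of tensors, and that the dependence of $S$ on $z$ cannot by itself cause the failure.

Let us describe the mechanism. A vortex of size $\ell$ and speed $K$ has energy $K^2\ell^3$. While crossing $B$ it loses the fraction $K^{p-3}\ell^{-p}$ of this energy. Both quantities can tend to zero with $\ell$ exactly if $p<9/5$. Hence arbitrarily fast vortices can reach any point of $Q$ at arbitrarily small cost.

Albritton and Dong [AD] used such fast transport for passive scalars with a prescribed drift. Here the vortex has to propel itself, and its viscous stress has to be dissipative at every point. In Section 3 we achieve this for the spherical vortex with swirl of Hicks and Moffatt [Hi, Mo]. In Section 4 we insert infinitely many such vortices. Fitting the coefficients to a given function goes back to De Giorgi [DG]; see also [JMS].

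The counterexample has two limitations. It is local, in that the vortices enter through $\partial B$. Moreover, its tensor is anisotropic and depends on $z$. It satisfies the customary uniform Hölder condition in $z$ only with an arbitrarily small loss in the growth exponent, see (4.9). We do not decide the question for the particular tensor $S_0$.

Throughout, $a\odot b=\frac12(a\otimes b+b\otimes a)$.

## 2. Partial regularity for the $p$-Stokes and $p$-Navier–Stokes systems

In this section $6/5<p\le2$, and $p\ge9/5$ if $\iota=1$. We write $S$ for $S+F$ and set $\mathcal V(\xi)=(1+|\xi|^2)^{\frac{p-2}4}\xi$. For $\xi_0$ in a bounded set, (1.2) gives
$$\big(S(z,\xi_0+\xi)-S(z,\xi_0)\big):\xi\ge c|\mathcal V(\xi)|^2,\qquad|S(z,\xi_0+\xi)-S(z,\xi_0)|\le C|\mathcal V(\xi)|.\tag{2.1}$$

Let $Q_r=(-r^2,r^2)\times B_r$ and fix a radial $0\le\psi\in C_0^\infty(B_1)$ with integral one. For $z_0+Q_\rho\Subset Q$ and a trace-free matrix $A$ with symmetric part $A^s$, we put $z=z_0+(\rho^2\tau,\rho y)$ and
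$$a(t)=\int v(t,x_0+\rho y)\psi(y)\,dy,\qquad w(\tau,y)=\frac{v(z)-a(t)}\rho-Ay.$$
The excess is
$$\Phi(z_0,\rho,A)=\sup_\tau\|w(\tau)\|_{L^2(B_1)}^2+\|\mathcal V(\varepsilon(w))\|_{L^2(Q_1)}^2+\inf_l\|\pi(z)-l\|^2_{L^{3/2}(Q_1)},$$
where $l$ is affine in $y$ with coefficients depending on $\tau$.

We assume $|A|+\sup|a|\le M$, and constants may depend on $M$. On $Q_1$ we have
$$\partial_\tau w+\nabla q=\operatorname{div}(T-N),\tag{2.2}$$
where $q$ differs from $\pi(z)$ by an affine function of $y$, and
$$T=S(z,A^s+\varepsilon(w))-S(z_0,A^s),\qquad N=\iota(v\otimes v-a\otimes a).$$
Since $\int w\psi\,dy=0$, testing (2.2) with $\psi$ controls the linear part of $q$. Normalizing the constant part suitably, we get
$$\begin{gathered}\|T\|_2\le C\big(\|\mathcal V(\varepsilon(w))\|_2+\rho^\alpha\big),\qquad\|N\|_{3/2}\le C\iota\rho(1+\|w\|_3^2),\\ \|q\|_{3/2}\le C\big(\inf_l\|\pi-l\|_{3/2}+\|T\|_2+\|N\|_{3/2}\big).\end{gathered}\tag{2.3}$$
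We abbreviate $\|\cdot\|_*=\|\cdot\|_{L^3_\tau L^2_y}$ and recall the interpolation inequality
$$\|w\|_{5p/3}\le C\sup_\tau\|w(\tau)\|_2^{2/5}\,\|\nabla w\|_p^{3/5}.\tag{2.4}$$
Note that $5p/3>2$, and that $5p/3\ge3$ if $\iota=1$.

We begin with a Caccioppoli inequality.

**Lemma 2.1.** *Let $r\in\{\frac12,1\}$. Suppose that $\partial_\tau g+\nabla k=\operatorname{div}G$ and $\operatorname{div}g=0$ in $Q_r$, where $|g|+|\nabla g|\le1$, $\partial_\tau g\in L^{3/2}_\tau L^\infty_y$ and $k\in L^{3/2}$. Assume*
$$E:=\|S(z,A^s+\varepsilon(g))-S(z_0,A^s)-G\|_\infty\le1.$$
*Set $e=w-g$ and $\mathcal N=\|q-k\|_{3/2}+\|T-G\|_2+\|N\|_{3/2}$, with norms taken on $Q_r$. Then*
$$\sup_{|\tau|<r^2/4}\int_{B_{r/2}}|e|^2+\int_{Q_{r/2}}|\mathcal V(\varepsilon(e))|^2\le C\Big(E^2+\|e\|_*^2+\mathcal N\|e\|_*+\iota\rho\big(\|e\|_3+\|e\|_3^3\big)\Big).$$

*Proof.* The field $v-\rho e$ is regular enough to be used as a test function after multiplication by a cut-off $\varphi$. Therefore (1.3) yields
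$$\frac12\int\varphi|e|^2(\tau)+\iint\varphi(T-G):\varepsilon(e)\le C\iint\Big(|e|^2+|T-G||e|+\iota\rho(|e|+|e|^3)\Big)+\iint(q-k)\,e\cdot\nabla\varphi.$$
By (2.1) and Young's inequality, $(T-G):\varepsilon(e)\ge c|\mathcal V(\varepsilon(e))|^2-CE^2$.

We have $\Delta(q-k)=\operatorname{div}\operatorname{div}(T-G-N)$. The Calderón–Zygmund theorem gives $q-k=q_1+q_2+h$ with
$$\|q_1\|_2\le C\|T-G\|_2,\qquad\|q_2\|_{3/2}\le C\|N\|_{3/2},$$
and with $h$ harmonic in $y$. On the support of $\varphi$, the norm of $h$ in $L^{3/2}_\tau L^\infty_y$ is at most $C\mathcal N$. We pair these three parts with $\|e\|_2$, $\|e\|_3$ and $\|e\|_*$ respectively, and use (2.3). ∎

**Lemma 2.2.** *Let $\mathcal A$ be a constant elliptic tensor on $\mathbb S^3$. Suppose that $\partial_\tau u+\nabla k=\operatorname{div}\mathcal A\varepsilon(u)$ and $\operatorname{div}u=0$ in $Q_1$. Then for all $j\ge0$*
$$\|\nabla^ju\|_{L^\infty(Q_{1/2})}+\|\nabla^jk\|_{L^{3/2}_\tau L^\infty_y(Q_{1/2})}\le C_j\big(\|u\|_{L^2_\tau W^{1,2}_y(Q_1)}+\|k\|_{L^{3/2}(Q_1)}\big).$$
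*In particular $\partial_\tau\nabla^ju\in L^{3/2}_\tau L^\infty_y(Q_{1/2})$, so $\nabla^ju$ is $\frac13$-Hölder continuous in time.*

*Proof.* We may mollify in space. Let $j\ge1$ and $r<R<1$. From $\Delta k=\operatorname{div}\operatorname{div}\mathcal A\varepsilon(u)$ we get, for some $m=m(j)$ and a.e. time,
$$\|\nabla^jk\|_{L^2(B_r)}\le C\|\nabla^{j+1}u\|_{L^2(B_R)}+C(R-r)^{-m}\big(\|u\|_{W^{j,2}(B_R)}+\|k\|_{L^1(B_1)}\big).$$
Insert this in the local energy identity for $\nabla^ju$ and use Korn's inequality. For
$$X(r)=\sup_{|\tau|<r^2}\|\nabla^ju\|^2_{L^2(B_r)}+\|\nabla^{j+1}u\|^2_{L^2(Q_r)}$$
this gives
$$X(r)\le\tfrac12X(R)+C(R-r)^{-m'}\big(\|u\|^2_{L^2_\tau W^{j,2}_y(Q_R)}+\|k\|_{L^1(Q_1)}^2\big).$$
The usual iteration over the radii removes $X(R)$. Induction on $j$ and Sobolev's embedding finish the proof. ∎

**Lemma 2.3.** *For every $M$ there are $\theta,\delta_0\in(0,1)$ and $C_0$ with the following property. If $|A|+\sup|a|\le M$ and $\delta^2:=\Phi(z_0,\rho,A)+\rho^\alpha\le\delta_0^2$, then there is a trace-free $A'$ such that*
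$$|A'-A|\le C_0\delta,\qquad\Phi(z_0,\theta\rho,A')+(\theta\rho)^\alpha\le\tfrac12\delta^2.$$

*Proof.* The numbers $\theta<\frac18$ and $C_0$ will be determined below in terms of $M$. Suppose the claim fails along a sequence with $\delta_n\to0$. We may assume that $z_{0,n}$ and $A_n$ converge, and we let $\mathcal A$ be the value of $D_\xi S$ at the limit of $(z_{0,n},A_n^s)$.

By Korn's inequality, $w_n/\delta_n$ is bounded in $L^\infty_\tau L^2_y\cap L^p_\tau W^{1,p}_y$. By (2.3), (2.4) and $\rho_n\le\rho_n^\alpha\le\delta_n^2$, the functions $T_n/\delta_n$ and $q_n/\delta_n$ are bounded in $L^2$ and $L^{3/2}$, while $N_n/\delta_n\to0$ in $L^{3/2}$. The Aubin–Lions lemma and (2.4) give a subsequence with
$$\|w_n/\delta_n-u\|_*\to0,\qquad q_n/\delta_n\rightharpoonup k.$$

The set $\{|\varepsilon(w_n)|>\delta_n^{1/2}\}$ has measure at most $C\delta_n$. Linearizing on its complement shows $T_n/\delta_n\rightharpoonup\mathcal A\varepsilon(u)$ and $\|\varepsilon(u)\|_2\le C$. Thus Lemma 2.2 applies to $(u,k)$.

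We use Lemma 2.1 on $Q_{1/2}$ with the comparison triple $\delta_n(u,k,\mathcal A\varepsilon(u))$. We have $E=o(\delta_n)$, $\|e_n\|_*=o(\delta_n)$ and $\mathcal N=O(\delta_n)$, so
$$\sup_{|\tau|<1/16}\int_{B_{1/4}}|e_n|^2+\int_{Q_{1/4}}|\mathcal V(\varepsilon(e_n))|^2=o(\delta_n^2).\tag{2.5}$$
By (2.1) it follows that $T_n/\delta_n\to\mathcal A\varepsilon(u)$ in $L^2(Q_{1/4})$. Hence $q_n/\delta_n=k+h_n+o(1)$ in $L^{3/2}(Q_{1/4})$, where $h_n$ is harmonic in $y$ and $\|h_n\|_{3/2}\le C$.

Set $A_n'=A_n+\delta_n\nabla u(0,0)$; this determines $C_0$. On $Q_\theta$, Lemma 2.2 gives
$$\theta^{-1}|u(\tau,y)-u(\tau,0)-\nabla u(0,0)y|+|\nabla u-\nabla u(0,0)|\le C\theta^{2/3}.$$
If $l_n$ is the first order Taylor polynomial of $k+h_n$ in $y$, then
$$\theta^{-10/3}\|k+h_n-l_n\|_{L^{3/2}(Q_\theta)}\le C\theta^{2/3}.$$
Together with (2.5), this yields $\limsup\delta_n^{-2}\Phi(z_{0,n},\theta\rho_n,A_n')\le C\theta^{4/3}$, with $C$ independent of $\theta$. We obtain a contradiction if $C\theta^{4/3}+\theta^\alpha<\frac12$. ∎

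**THEOREM 2.4.** *Let $6/5<p\le2$, and let $p\ge9/5$ if $\iota=1$. Let $S$ be admissible and let $(v,\pi)$ be a suitable weak solution to (1.1). Then there is an open set of full measure in $Q$ on which $v$ is locally bounded and $\nabla v$ is locally Hölder continuous.*

*Proof.* Let $z_0$ be a parabolic Lebesgue point of $v$, $\nabla v$ and $\pi$ in $L^2$, $L^p$ and $L^{3/2}$ respectively, and let $A=\nabla v(z_0)$. By the equation, the oscillation of $a$ on $(t_0-\rho^2,t_0+\rho^2)$ is $O(\rho)$. Its mean tends to $v(z_0)$, so $a$ stays bounded as $\rho\to0$.

Set $Y(\rho)=\sup_\tau\|w(\tau)\|_2^2$. Then $\|\nabla w\|_p=o(1)$ and $\Phi(z_0,\rho,A)=Y(\rho)+o(1)$. From (2.3) and (2.4),
$$\|w\|_{5p/3}=o(1)Y^{1/5},\qquad\|w\|_*\le Y^{1/6}\|w\|_2^{2/3}=o(1)Y^{3/10},\qquad\mathcal N\le C(1+Y^{2/5}).$$
Lemma 2.1 with $g=k=G=0$ gives $Y(\rho/2)\le o(1)(1+Y(\rho))$. Hence $\Phi(z_0,\rho,A)\to0$ along a dyadic sequence of radii.

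Fix a small radius $2\rho$ from this sequence. For $z$ near $z_0$ we have $\Phi(z,\rho,A)\le C\Phi(z_0,2\rho,A)$, and the corresponding means are bounded. We iterate Lemma 2.3 at $z$. The changes of $A$ and $a$ in step $j$ are at most $C2^{-j/2}\delta$. So the bound $M$ is preserved if it was chosen with some room and $\delta$ is small.

By Korn's inequality, the mean of $|\nabla v-A_j|$ over $z+Q_{\theta^j\rho}$ is at most $C2^{-j/2}$. Campanato's theorem shows that $\nabla v$ is Hölder continuous near $z_0$. The bound on the means shows that $v$ is bounded there. ∎

## 3. A dissipative spherical vortex

In this section $6/5<p<2$. We write $e=e_3$ and $y=\rho n$ with $|n|=1$, and we use spherical angles $\theta,\varphi$, so that $n_3=\cos\theta$.

For $f=f(\rho)$ let
$$\mathcal P[f]=\operatorname{curl}\big(\tfrac12f\,e\times y\big)=fe+\tfrac12\rho f'(e-n_3n).$$
The nonzero spherical components of $\varepsilon(\mathcal P[f])$ are
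$$\varepsilon_{\rho\rho}=-2\varepsilon_{\theta\theta}=-2\varepsilon_{\varphi\varphi}=f'\cos\theta,\qquad\varepsilon_{\rho\theta}=-\tfrac12\big(f'+\tfrac12\rho f''\big)\sin\theta.\tag{3.1}$$

Let $j(s)=(\sin s-s\cos s)/s^3$ and
$$g_\mu(s)=-3\,\frac{j(\mu s)-j(\mu)}{\mu j'(\mu)}=\tfrac32(1-s^2)+O(\mu^2).$$
This function is analytic in $(\mu^2,s^2)$ for small $\mu$. It satisfies $g_\mu(1)=0$ and $g_\mu'(1)=-3$.

Fix a small $\mu_0>0$. For $a\in[1,2]$ define $\mu=\mu(a)$ by $\mu(1)=\mu_0$ and the requirement that $a\mu\int_0^1s^4g_\mu\,ds$ be constant. Then $\mu$ is comparable to $\mu_0$ and $\partial_a\mu=O(\mu_0)$. The vortex of radius $a$ is
$$U=\mathcal P[f]+\Omega\,e\times y,\qquad(f,\Omega)=\begin{cases}\Big(a^{-3}\big(1+g_\mu(\rho/a)\big),\ \dfrac{\mu}{2a^4}\,g_\mu(\rho/a)\Big),&\rho\le a,\\[1mm](\rho^{-3},\ 0),&\rho\ge a.\end{cases}$$
It is solenoidal and Lipschitz continuous, and $U=-\frac12\nabla(y_3/\rho^3)$ for $\rho>a$.

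A dot denotes $\partial_a$. The function $\dot f$ is Lipschitz and vanishes for $\rho\ge a$. Our choice of $\mu(a)$ means $\int_0^\infty\rho^4\dot\Omega\,d\rho=0$. For $\rho<a$ we have, up to factors $1+O(\mu_0^2)$,
$$f'=-3a^{-5}\rho,\qquad f''=-3a^{-5},\qquad\dot f'=15a^{-6}\rho,\qquad\Omega'=-\tfrac32\mu a^{-6}\rho,\tag{3.2}$$
and $|\dot\Omega|\le C\mu_0$.

**Lemma 3.1** (Hicks, Moffatt)**.** *There is a continuous $P$ with $|P|\le C(1+\rho)^{-3}$ and*
$$-a^{-3}\partial_3U+\operatorname{div}(U\otimes U)+\nabla P=0\quad\text{in }\mathbb R^3.$$

*Proof.* Set $X=U-a^{-3}e$, $G=f-a^{-3}$ and $k=\mu/a$. For $\rho<a$ we have $X=\mathcal P[G]+\frac k2G\,e\times y$, and $G''+4G'/\rho+k^2G$ equals a constant $-2c$. Hence $\operatorname{curl}X=kX+c\,e\times y$, and
$$\operatorname{curl}X\times X=\tfrac c2\nabla\big(G|e\times y|^2\big).$$
For $\rho>a$ the field $X$ is irrotational. Since $G(a)=0$, we may take
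$$P=\tfrac12\big(a^{-6}-|X|^2-c\,G|e\times y|^2\mathbf 1_{\rho<a}\big).\qquad∎$$

We now show that the slow expansion of the vortex is produced by a stress which is dissipative everywhere. This is impossible for Hill's vortex, which is the case $\mu=0$. On the equator of the sphere $\rho=a$ its strain is a pure shear that changes sign across the sphere, whereas the tangential traction must be continuous. The swirl allows us to move dissipation from the poles to the equator.

**THEOREM 3.2.** *Let $d_0=\rho(1+\rho)^{-5}$. For suitable $\mu_0=\mu_0(p)$ there is a symmetric field $\sigma=\sigma(a,y)$ with $\operatorname{div}\sigma=\dot U$ and*
$$|\varepsilon(U)|\le Cd_0,\qquad|\sigma|\le Cd_0^{p-1},\qquad\sigma:\varepsilon(U)\ge c\,d_0^p.\tag{3.3}$$
*It is $(p-1)$-Hölder continuous near $y=0$. Elsewhere it is smooth, up to either side of $\{\rho=a\}$. Its jump there is a linear combination of $I$ and $n\otimes n$. For $\rho\ge3$ it is homogeneous of degree $-4(p-1)$.*

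*Proof.* We combine four fields.

i) Let
$$\sigma^1=-\frac{\dot f'}{2\rho}\,y_3\,y\otimes y+\big(\dot f+\tfrac12\rho\dot f'\big)y_3I,\qquad\sigma^2=\frac2{\rho^5}\int_0^\rho s^4\dot\Omega\,ds\;(e\times y)\odot y.$$
Both vanish for $\rho>a$, and $\sigma^2$ is continuous. Direct differentiation gives $\operatorname{div}\sigma^1=\mathcal P[\dot f]$ and $\operatorname{div}\sigma^2=\dot\Omega\,e\times y$. The first identity is linear in $\dot f$ and extends from smooth to Lipschitz functions.

We have $\varepsilon(\Omega\,e\times y)=\Omega'(e\times y)\odot n$. With (3.1) and (3.2) we find for $\rho<a$
$$\sigma^1:\varepsilon(U)=-\tfrac12\rho^2\dot f'f'n_3^2\ge c\rho^4n_3^2,\qquad|\sigma^2:\varepsilon(U)|\le C\mu_0^2\rho^4.\tag{3.4}$$

ii) For an axisymmetric scalar $\phi$, the field $\sigma^3=\nabla^2\phi-\Delta\phi\,I$ is divergence free. If $\phi=H(\rho)y_3$, then (3.1) gives
$$\sigma^3:\varepsilon(U)=(\rho H')'f'\,n_3^2+H'\big(f'+\tfrac12\rho f''\big)(1-n_3^2).\tag{3.5}$$
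For $\rho\le\frac12$ we take $\phi=-\rho^py_3/p$. There (3.5) is at least $c\rho^p$.

Let $m=4(p-1)$. If $p>5/4$, we take $H'=\rho^{-m}$ for $\rho\ge\frac34$. For $\rho>a$, (3.5) then equals
$$3\rho^{-4p}\big(1-n_3^2+(m-1)n_3^2\big)\ge c\rho^{-4p}.$$

If $p\le5/4$, we use the same $H$ and add $-\frac1{10}\rho^{2-m}P_3(n_3)$ to $\phi$, where $P_3(s)=\frac12(5s^3-3s)$. For $\rho>a$ and $s=n_3$, (3.1) gives
$$\nabla^2(\rho^{2-m}P_3):\varepsilon(U)=\tfrac32\rho^{-4p}\Big(-\big(10+2(1-m)^2\big)sP_3+2(1-m)(1-s^2)P_3'\Big).$$
We have $\frac45\le m\le1$, $|sP_3|\le1$ and $|(1-s^2)P_3'|\le\frac32$. Therefore
$$\sigma^3:\varepsilon(U)\ge\tfrac32\rho^{-4p}\Big(2-\tfrac{39}{10}s^2+\tfrac52s^4-\tfrac1{125}-\tfrac3{50}\Big)\ge\tfrac35\rho^{-4p}.$$

In both cases we extend $\phi$ smoothly to $\frac12\le\rho\le\frac34$, independently of $a$ and $\mu_0$.

iii) Let $0\le\omega\in C_0^\infty(\frac14,3)$ with $\omega=1$ on $[\frac12,2]$. Set $r=|e\times y|$ and
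$$b=\operatorname{curl}\big(\omega(\rho)\rho^{-5}r^2y_3\,e\times y\big),\qquad\sigma^4=2r^{-2}(e\times y)\odot b.$$
The field $b$ is axisymmetric, solenoidal, has no swirl, and equals $r^2$ times a smooth field. Hence $\sigma^4$ is smooth. It is divergence free, since $b\cdot\nabla(e_\varphi/r)=-(e_\varphi/r)\cdot\nabla b$.

Only the swirl contributes to its work, and $b\cdot n=\omega\rho^{-2}(1-n_3^2)(5n_3^2-1)$. So for $\rho<a$
$$\sigma^4:\varepsilon(U)=\Omega'\,b\cdot n\ge\omega\rho^{-2}|\Omega'|\,(1-6n_3^2),\tag{3.6}$$
while $\sigma^4:\varepsilon(U)=0$ for $\rho>a$.

iv) Define $\sigma=\sigma^1+\sigma^2+\kappa(\sigma^3+L\mu_0^{-1}\sigma^4)$. The weight $\tilde\omega=\omega\rho^{-2}|\Omega'|/\mu_0$ is bounded, vanishes for $\rho\le\frac14$, and is bounded below on $[\frac12,a)$, all uniformly in small $\mu_0$.

First choose $L$ such that $\sigma^3:\varepsilon(U)+L\tilde\omega\ge c\rho^p$ for $\rho<a$. Next choose $\kappa$ so small that $6\kappa L\tilde\omega n_3^2$ is dominated by the first term in (3.4). Finally choose $\mu_0$ so small that the work of $\sigma^2$ is absorbed. This proves the lower bound in (3.3) for $\rho<a$, and ii) proves it for $\rho>a$. The remaining assertions can be read off from the formulas. ∎

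We have to smooth the vortex and to remove the zero of its strain at $y=0$. For this purpose, note that there is a linear map $E\mapsto\Theta_E$ from $\mathbb S^3$ to $C_0^\infty(B_2;\mathbb S^3)$ such that
$$\operatorname{div}\Theta_E=0,\qquad\Theta_E=E\quad\text{on }B_1.$$
Indeed, for $E=e_1\otimes e_1$ take the plane Airy stress of $\frac12y_2^2$ times a cut-off. Rotations of this matrix span $\mathbb S^3$.

**Lemma 3.3.** *For small $\beta>0$ let $d=(\rho+\beta)(1+\rho)^{-5}$. There are $\tilde U,\tilde P,\tilde\sigma,\mathcal R$, smooth in $(a,y)$, with the following properties. The constants depend only on $p$.*

*a) We have $\operatorname{div}\tilde U=0$, $\operatorname{div}\tilde\sigma=\partial_a\tilde U$ and*
$$-a^{-3}\partial_3\tilde U+\operatorname{div}(\tilde U\otimes\tilde U)+\nabla\tilde P=\operatorname{div}\mathcal R.$$

*b) The estimates (3.3) hold for $\tilde U$, $\tilde\sigma$ and $d$. Moreover $|\tilde U(a,0)|\ge c$ and*
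$$|\tilde U|+|\tilde P|+(1+\rho)|\nabla\tilde U|\le C(1+\rho)^{-3},\qquad|\mathcal R|\le C\beta^2(1+\rho)^{-8}.$$

*c) For $\rho\ge4$ we have $\tilde U=U$, and each derivative of $\tilde\sigma$ or $\mathcal R$ gains a factor $\rho^{-1}$. Everywhere, the first derivatives of $\nabla\tilde U$, $\tilde\sigma$ and $\mathcal R$ in $(a,y)$ are bounded by $C\beta^{-2}$.*

*Proof.* Let a bar denote radial mollification in $y$ at scale $\beta^2$. Let $E=2e_1\odot e_2$, and choose a solenoidal $Z_0\in C_0^\infty(B_2)$ with $Z_0=Ey$ on $B_1$. With constants $L',R$ to be fixed, put $Z=R\beta^2Z_0(y/(R\beta))$ and
$$\tilde U=\bar U+Z,\qquad\tilde\sigma=\bar\sigma+L'\beta^{p-1}\Theta_E\big(y/(R\beta)\big),\qquad\tilde P=\bar P,$$
$$\mathcal R=\tilde U\otimes\tilde U-\overline{U\otimes U}-2a^{-3}e\odot Z.$$
Everything is immediate except the lower bound in (3.3). Away from the origin and the sphere $\rho=a$, mollification changes $\sigma$ and $\varepsilon(U)$ by relative errors $o(1)$.

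Near the sphere, $\bar\sigma$ and $\varepsilon(\bar U)$ equal the same convex combination of their one-sided traces, up to $o(1)$. The jump of $\varepsilon(U)$ has the form $n\odot\xi$ with $\xi\perp n$, so it is orthogonal to the jump of $\sigma$. Hence $\bar\sigma:\varepsilon(\bar U)$ is, up to $o(1)$, a convex combination of the one-sided values of $\sigma:\varepsilon(U)$.

Near the origin, the linear part of $\varepsilon(U)$ is a multiple of $y_3I-3e\odot y$. So $E:\varepsilon(U)=O(\rho^2)$, and for $\rho\le R\beta$ we get
$$\tilde\sigma:\varepsilon(\tilde U)\ge c\rho^p-C\rho^{p-1}\beta+2L'\beta^p-o(\beta^p).$$
This is at least $c'(\rho+\beta)^p$ if $L'$ is large, independently of $R$. For $R\beta\le\rho\le2R\beta$, the added terms have relative size $O(R^{-1}+L'R^{1-p})$. We fix $R$ large and then take $\beta$ small. ∎

## 4. Failure of partial regularity for $p<9/5$

From now on $\iota=1$ and $6/5<p<9/5$. The next lemma sends one vortex through a given smooth flow. The stress law is kept wherever the strain is moderate, and the force changes very little.

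**Lemma 4.1.** *There is $c_0=c_0(p)>0$ with the following property. Let $\bar S\in C^\infty(\overline Q\times\mathbb S^3)$ coincide with $S_0$ for large $|\xi|$. Let $\bar v,\bar\pi,\bar F$ be smooth on $\overline Q$ and solve (1.1) with the tensor $\bar S$. Let $z_*\in Q$. For all small $\ell>0$ and $M=\ell^{-1/1000}$ there are $v,\pi,F,\Sigma$, smooth on $\overline Q$, such that:*

*a) $\operatorname{div}v=0$ and $\partial_tv+\operatorname{div}(v\otimes v)+\nabla\pi=\operatorname{div}(\Sigma+F)$.*

*b) $\Sigma=\bar S(z,\varepsilon(v))$ where $|\varepsilon(v)|\le c_0M$. At all other points*
$$\Sigma:\varepsilon(v)\ge c_0|\varepsilon(v)|^p,\qquad|\Sigma|\le c_0^{-1}|\varepsilon(v)|^{p-1}.$$

*c) $|\nabla_z\varepsilon(v)|+|\nabla_z\Sigma|\le\ell^{-11}$.*

*d) As $\ell\to0$, we have $|v(z_*)|\to\infty$ and*
$$\|v-\bar v\|_{L^\infty_tL^2_x\cap L^p_tW^{1,p}_x\cap L^3}+\|\pi-\bar\pi\|_{L^{3/2}}+\|F-\bar F\|_{C^{1/5}(\overline Q)}\to0.$$

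*Proof.* In this proof $C$ may depend on the given flow, while $c$ and $C_p$ depend only on $p$. Since $p<9/5$, we can fix $\gamma$ with
$$\max\Big\{\frac{29}{20},\frac p{3-p}\Big\}<\gamma<\frac32.$$
Set
$$K=\ell^{-\gamma},\qquad s=K/\ell,\qquad\beta=M/s,\qquad r=(K\ell^3/M)^{1/4}.$$
Then, as $\ell\to0$,
$$K^2\ell^3\to0,\qquad K^{p-3}\ell^{-p}\to0,\qquad\ell^2s^{2-p}\to0,\qquad r\le\ell^{3/8},\qquad M^2/r\le\ell^{-0.39}.\tag{4.1}$$

i) *The vortex.* Extend $\bar v$ to a smooth compactly supported field on $\mathbb R^4$. On $J=\{|t-t_*|\le100/K\}$ define
$$a(t)=\tfrac32+K^{p-2}\ell^{-p}(t-t_*),\qquad h'=Ka^{-3}e+\bar v(t,h),\qquad h(t_*)=x_*.$$
By (4.1) we have $a(t)\in[1,2]$. Moreover $|h(t)|\ge4$ for $|t-t_*|\ge50/K$.

Put $b(t)=\bar v(t,h(t))$ and $y=(x-h(t))/\ell$. With the fields of Lemma 3.3 evaluated at $(a(t),y)$, let
$$w_1=K\tilde U,\qquad q_1=K^2\tilde P,\qquad\sigma_1=s^{p-1}\tilde\sigma+K^2\mathcal R.$$
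Since $K\ell a'=s^{p-1}$, Lemma 3.3 a) gives
$$\partial_tw_1+b\cdot\nabla w_1+\operatorname{div}(w_1\otimes w_1)+\nabla q_1=\operatorname{div}\sigma_1.\tag{4.2}$$
We have $K^2\beta^2=M^2\ell^2\to0$, so the term $K^2\mathcal R$ is negligible. Hence
$$c\,sd\le|\varepsilon(w_1)|\le C_p\,sd,\qquad|\sigma_1|\le C_p(sd)^{p-1},\qquad\sigma_1:\varepsilon(w_1)\ge c(sd)^p.\tag{4.3}$$

Let $\zeta\in C_0^\infty(J)$ satisfy $0\le\zeta\le1$, $|\zeta'|\le CK$, and $\zeta=1$ for $|t-t_*|\le50/K$. At times when $|h|\ge4$, we have $w_1=\nabla\phi_1$ in $B$ with $|\phi_1|\le CK\ell^3$. Thus (4.2) holds in all of $Q$ for
$$w=\zeta w_1,\qquad\sigma_w=\zeta\sigma_1,\qquad q=\zeta q_1+\tfrac12(\zeta-\zeta^2)|w_1|^2-\zeta'\phi_1,$$
extended by zero for $t\notin J$. Scaling and (4.1) give
$$\sup_t\int_B|w|^2+\int_Q\big(|w|^3+|q|^{3/2}+|\nabla w|^p\big)\le CK^2\ell^3\big(1+K^{p-3}\ell^{-p}\big)\to0.\tag{4.4}$$

ii) *Correction of the far field.* Let $\chi$ be a standard cut-off which equals $1$ for $|x-h|\le r$ and vanishes for $|x-h|\ge2r$. We set $\chi=0$ for $t\notin J$. On $\operatorname{supp}\chi\cap\overline Q$ we have $\zeta=1$ and $sd\ge cM$.

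Outside this support we want to keep the given stress law. The mismatch is
$$\Xi=(1-\chi)\Big(\bar S\big(z,\varepsilon(\bar v+w)\big)-\bar S\big(z,\varepsilon(\bar v)\big)-\sigma_w\Big).$$
It vanishes for $t\notin J$. For $|x-h|\ge r$ we have $|\nabla^j\varepsilon(w)|+|\nabla^j\sigma_w|\le CMr^{-j}$. Hence $|\Xi|\le CM$, and by (4.1)
$$\|\Xi(t)\|_{C^j(\overline B)}\le CM^{j+1}r^{-j}\le C\ell^{-0.39j}\qquad(j\ge1).$$

Extend $\Xi(t)$ to a field supported in $B_2$ by a fixed linear extension operator which is bounded in every $C^j$. Put
$$q_u=\Delta^{-1}\operatorname{div}\operatorname{div}\Xi,\qquad u(t)=\int_0^t(\operatorname{div}\Xi-\nabla q_u)\,dt'.$$
Then $u$ is solenoidal. Schauder estimates and interpolation give $\|\partial_tu\|_{C^j}\le C\ell^{-2(j+1)/5}$. Since $|J|\le C\ell^{7/5}$, we obtain
$$|u|\le C\ell,\qquad|\nabla u|\le C\ell^{3/5},\qquad|\nabla^2u|\le C,\qquad\|q_u\|_{L^{3/2}}\le CM|J|^{2/3}\to0.\tag{4.5}$$

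iii) *The interaction terms.* Set $v=\bar v+w+u$ and $\pi=\bar\pi+q+q_u$. Define
$$N=2(\bar v-b+u)\odot w+2\bar v\odot u+u\otimes u-\Theta_{E(t)}(y),\qquad E(t)=2(u\odot w)(t,h(t)).$$
We have $\operatorname{div}\Theta_{E(t)}=0$ and $\operatorname{div}(2b\odot w)=b\cdot\nabla w$. Therefore
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla\pi=\operatorname{div}\big(\bar S(z,\varepsilon(\bar v))+\bar F+\sigma_w+\Xi+N\big).\tag{4.6}$$

For $t\notin J$ we have $|N|\le C\ell$. For $t\in J$ we claim
$$|N|\le C(\ell+|x-h|)^2\,sd+C\ell.\tag{4.7}$$
If $|y|\ge1$, this follows from $|\bar v-b+u|\le C\ell|y|$, $|w|\le CK|y|^{-3}$ and $|E|\le C\ell K$. If $|y|\le1$, then $\Theta_{E(t)}$ equals the value of the first term of $N$ at $x=h$. The gradient of that term is at most $CK$ there. So the difference is at most $CK\ell|y|\le C\ell^2sd$, which proves (4.7).

For $|y|\ge1$ the quantity $(\ell+|x-h|)^2(sd)^{2-p}$ is comparable to a power of $|y|$. On $\operatorname{supp}\chi$ it is therefore bounded by $C\max\{\ell^2s^{2-p},r^2M\}$, which tends to zero. Consequently
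$$|N|=o(1)(sd)^{p-1}\ \text{ on }\operatorname{supp}\chi,\qquad|N|\le C(r^2M+\ell)\le C\ell^{3/5}\ \text{ on }\operatorname{supp}(1-\chi).\tag{4.8}$$

iv) *Conclusion.* Define
$$\Sigma=\chi\big(\bar S(z,\varepsilon(\bar v))+\sigma_w+N\big)+(1-\chi)\bar S(z,\varepsilon(v)),$$
$$F=\bar F+(1-\chi)\big(N+\bar S(z,\varepsilon(\bar v+w))-\bar S(z,\varepsilon(v))\big).$$
Then (4.6) is exactly a).

On $\operatorname{supp}\chi$ we have $sd\ge cM\to\infty$, whereas $\varepsilon(\bar v+u)$ and $\bar S(z,\varepsilon(\bar v))$ stay bounded. By (4.3) and (4.8), for small $\ell$ we have $|\varepsilon(v)|>c_0M$ there, and the first bracket in $\Sigma$ satisfies both inequalities in b). Here $c_0$ depends only on $p$.

Wherever $|\varepsilon(v)|>c_0M$, we have $\bar S(z,\varepsilon(v))=S_0(\varepsilon(v))$, which satisfies these inequalities as well. They are preserved under convex combinations. This proves b).

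Part c) follows from Lemma 3.3 c), since $s\le\ell^{-5/2}$, $\beta^{-2}\le\ell^{-5}$ and $|\nabla_zy|+|a'|\le C\ell^{-5/2}$.

By (4.5) and (4.8) we have $|F-\bar F|\le C\ell^{3/5}$. On $\operatorname{supp}(1-\chi)$, the first derivatives in $z$ of all terms in $F-\bar F$ are bounded by $CMK/r\le C\ell^{-2}$. Interpolation gives
$$\|F-\bar F\|_{C^{1/5}}\le C\ell^{12/25-2/5}\to0.$$
Together with (4.4), (4.5) and $|v(z_*)|\ge cK-C$, this proves d). ∎

We can now state the main result.

**THEOREM 4.2.** *Let $6/5<p<9/5$ and $\kappa>0$. There are $W\in C^\infty(\overline Q\times\mathbb S^3)$, $F\in C^{1/5}(\overline Q;\mathbb S^3)$ and a suitable weak solution $(v,\pi)$ to (1.1) with $\iota=1$ and $S=D_\xi W$ such that the following hold.*

*a) $S$ is admissible, with $\lambda,\Lambda$ depending only on $p$, and $S=S_0$ for $|\xi|\le1/\kappa$. There is an absolute constant $k_0$ such that for all $\delta\in(0,1)$*
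$$|S(z,\xi)-S(z',\xi)|\le C_p|z-z'|^{\delta/k_0}(1+|\xi|)^{p-1+\delta}.\tag{4.9}$$

*b) Equality holds in (1.3), and*
$$\|v\|_{C([0,1];L^2)}+\|\nabla v\|_{L^p}+\|v\|_{L^3}+\|\pi\|_{L^{3/2}}+\|F\|_{C^{1/5}}\le\kappa.$$

*c) $v\notin L^\infty(O)$ for every nonempty open set $O\subset Q$.*

*Proof.* For a symmetric positive definite operator $\mathbb A$ on $\mathbb S^3$ let
$$W_{\mathbb A}(\xi)=\frac1p(1+\mathbb A\xi:\xi)^{p/2}.$$
Its gradient satisfies (1.2), with constants depending only on $p$ and on bounds for $\mathbb A$ and $\mathbb A^{-1}$. Note that $D_\xi W_I=S_0$.

Fix a dense sequence $(z_k)$ in $Q$. We start with $v_0=0$, $\pi_0=0$, $F_0=0$ and $W_0=W_I$. Suppose that $(v_{k-1},\pi_{k-1},F_{k-1})$ is a smooth solution for the tensor $D_\xi W_{k-1}$, and that $W_{k-1}=W_I$ for large $|\xi|$. We apply Lemma 4.1 at $z_k$ with a small $\ell=\ell_k$. This gives $v_k,\pi_k,F_k,\Sigma$ and a level $M=M_k$.

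i) *Realizing $\Sigma$ by a convex potential.* Write $D=\varepsilon(v_k)$. Where $|D|\le c_0M/2$, set $\mathbb A_k=I$. Elsewhere let $\tau>0$ be the unique solution to $(1+\tau)^{\frac{p-2}2}\tau=\Sigma:D$, and put
$$Y=(1+\tau)^{\frac{2-p}2}\Sigma,\qquad\mathbb A_k=I-\frac{D\otimes D}{|D|^2}+\frac{Y\otimes Y}{Y:D}.$$
Then $\mathbb A_kD=Y$ and $Y:D=\tau$. Hence $D_\xi W_{\mathbb A_k}(D)=\Sigma$ at these points.

By Lemma 4.1 b), $\tau$ is comparable to $|D|^2$ and $|Y|\le C_p|D|$. So $\mathbb A_k$ lies in a compact set of positive definite operators which depends only on $p$.

For $c_0M/2<|D|\le c_0M$ we have $\Sigma=S_0(D)$, so that $Y=D$ and $\mathbb A_k=I$. Thus $\mathbb A_k$ is smooth on $\overline Q$. By Lemma 4.1 c), $|\nabla_z\mathbb A_k|\le C_p\ell^{-11}$.

Choose a compactly supported cut-off $0\le\vartheta_k(\xi)\le1$, slowly varying in $\log|\xi|$, such that
$$\vartheta_k=1\ \text{ for }c_0M\le|\xi|\le\max|D|,\qquad|\nabla^j\vartheta_k|\le\kappa_0|\xi|^{-j}\quad(j=1,2).$$
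Its support can be taken in $\{|\xi|\ge c_1M\}$ with $c_1=c_1(c_0,\kappa_0)$. Define
$$W_k=W_{k-1}+\vartheta_k(W_{\mathbb A_k}-W_I).$$
We take $\ell_k$ so small that $c_1M$ exceeds $1+1/\kappa$, as well as $\max|\varepsilon(v_i)|$ and $\sup\{|\xi|:\vartheta_i(\xi)\ne0\}$ for all $i<k$.

On $\operatorname{supp}\vartheta_k$, the Hessian of $W_k$ is a convex combination of the Hessians of $W_I$ and $W_{\mathbb A_k}$, up to an error $C_p\kappa_0|\xi|^{p-2}$. Fixing $\kappa_0=\kappa_0(p)$ small, we obtain (1.2) with constants independent of $k$.

Moreover $D_\xi W_k(z,D)=\Sigma$ on all of $\overline Q$. Indeed, $\mathbb A_k=I$ where $|D|\le c_0M$. At the other points, $\vartheta_k(D)=1$ and $\nabla\vartheta_k(D)=0$.

ii) *The limit tensor.* The supports of the $\vartheta_k$ are disjoint and tend to infinity. So $W=\lim W_k$ is smooth and $S=D_\xi W$ is admissible. Later modifications do not affect the range of $\varepsilon(v_k)$. Hence every $(v_k,\pi_k)$ solves (1.1) with the same tensor $S$ and the force $F_k$.

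On $\operatorname{supp}\vartheta_k$ we have $\ell_k^{-1}\le C_p|\xi|^{1000}$ and
$$|S(z,\xi)-S(z',\xi)|\le C_p\min\{1,\ell_k^{-11}|z-z'|\}\,|\xi|^{p-1}.$$
This gives (4.9) with $k_0=11000$, and a) is proved.

iii) *The limit solution.* By Lemma 4.1 d), we can choose $\ell_k$ so small that the increments at step $k$, measured in the sum of the norms in b), are at most $2^{-k}\kappa$, and that $|v_k(z_k)|>k+1$. Let $O_k\subset Q$ be a ball around $z_k$, of radius at most $1/k$, on which $|v_k|>k+1$. We also require
$$\|v_k-v_{k-1}\|_{L^3}\le2^{-k}\min_{i<k}|O_i|^{1/3}.$$

Then $(v_k,\pi_k,F_k)$ converges strongly in the norms in b) to a limit $(v,\pi,F)$, and $S(z,\varepsilon(v_k))\to S(z,\varepsilon(v))$ in $L^{p'}(Q)$. So (1.1) and the local energy equality pass to the limit. This proves b).

Finally, $\|v-v_k\|_{L^3}\le|O_k|^{1/3}$, and hence $\|v\|_{L^\infty(O_k)}\ge k$. Every nonempty open subset of $Q$ contains $O_k$ for infinitely many $k$. This proves c). ∎

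**Remark 4.3.** Theorem 2.4 applies to the Stokes system with the tensor $S$ and the force $F$ of Theorem 4.2. So all its suitable weak solutions are partially regular, and it is the convective term alone that destroys this property. Moreover, $\kappa$ is arbitrary while $\lambda$ and $\Lambda$ are fixed. Thus for $p<9/5$, smallness of the quantities in b) does not imply boundedness near even a single point.
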